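# Steady states of a classical fluid damped only at its walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finitely many particles in a bounded container, interacting through the Lennard-Jones potential or any other analytic pair potential with a singular repulsive core. Friction and noise act only in an arbitrarily thin layer along the wall, whose temperature may vary from point to point. At every density and for every temperature profile, we show that there is exactly one absolutely continuous steady state. It attracts every initial condition outside an explicit null set, and it produces entropy unless the temperature is uniform. Relaxation is exponentially fast for repulsive forces or under gravity. For the Lennard-Jones fluid in a large container without gravity, the distance to the steady state is $t^{-d+o(1)}$. The proof rests on a Lyapunov function for the adjoint generator, obtained by gluing two correctors to the Gibbs weight.

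*Keywords:* nonequilibrium steady states, Lennard-Jones fluid, degenerate damping, Lyapunov construction.
*MSC2020:* 60H10, 82C05, 37A25, 35H10.

## 1. Introduction

This paper concerns the long-time behavior of $N$ particles in a container $\Lambda\subset\mathbb R^d$, governed by

$$
dq_i=p_i\,dt,\qquad dp_i=-\nabla_{q_i}\mathcal V(q)\,dt-\gamma(q_i)p_i\,dt+\sqrt{2\gamma(q_i)T(q_i)}\,dB_i. \tag{1.1}
$$

The $B_i$ are independent Brownian motions in $\mathbb R^d$, and

$$
\mathcal V(q)=\sum_{i<j}U(|q_i-q_j|)+\sum_i\big(\Phi(q_i)-g\cdot q_i\big).
$$

Here $U$ is a pair potential, $\Phi$ is the wall potential, and $g\in\mathbb R^d$ is a constant field, possibly zero. We are interested in friction coefficients $\gamma$ that vanish except near $\partial\Lambda$. The interior then obeys Newton's equations, and the wall acts as a heat reservoir with temperature profile $T$. For constant $T$ the Gibbs measure is invariant. Otherwise there is no formula for a steady state, and its existence has to be proved.

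### Previous Literature

The existence and uniqueness of steady states for Hamiltonian systems driven at their boundary is the starting point of the program on Fourier's law set out by Bonetto, Lebowitz and Rey-Bellet [BLR]. For fluids, the closest results known to us are those of Goldstein, Lebowitz and Presutti [GLP] and of Goldstein, Kipnis and Ianiro [GKI]. They model the wall by Maxwell's diffuse reflection and require a special class of long-range repulsive potentials. We know of no such result, for either kind of wall, that covers the Lennard-Jones potential $U(r)=r^{-12}-r^{-6}$. Langevin layers as in (1.1) are a standard wall model in molecular dynamics [BM].

Much more is known for oscillator chains and networks [EPR1, RT, HaM, CE, CEHR]; see [GLM, Lu] for recent work. There the reservoirs act at all times on fixed particles. In a fluid, all the particles may stay away from the reservoir for an arbitrarily long time.

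Langevin dynamics with singular potentials is well understood when every particle is damped everywhere [CG, HeM, LM]. Spatially degenerate thermalization has been studied for independent particles [DHHM]. In particular, a collisionless gas between diffusely reflecting walls relaxes at the rate $t^{-d}$ because of its slow particles [AG, BF].

### Statement of the Main Results

We address the following question.

**Question 1.1.** Does a fluid with realistic pair forces, thermalized only at its wall, reach a unique steady state for every temperature profile? If so, how quickly?

The following hypotheses are in force throughout.

**Assumption 1.2.** We have $d\ge2$ and $N\ge2$, and $\Lambda$ is bounded, open and connected, with smooth boundary. Moreover:

- (A1) $U$ is real analytic on $(0,\infty)$, with $U(r)\to\infty$ and $U'(r)\to-\infty$ as $r\downarrow0$.
- (A2) $\Phi\in C^\infty(\Lambda)$. Near $\partial\Lambda$ it equals $\Phi_0(\operatorname{dist}(\cdot,\partial\Lambda))$, where $\Phi_0(r)\to\infty$ and $\Phi_0'(r)\to-\infty$ as $r\downarrow0$.
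- (A3) $\sqrt\gamma$ and $T$ belong to $C^\infty(\bar\Lambda)$, and $T>0$. There is $\gamma_0>0$ such that $\gamma\ge\gamma_0$ wherever $\nabla\Phi\ne0$.

Condition (A1) covers the Lennard-Jones potential, inverse power laws, and the repulsive Coulomb and Yukawa potentials. Condition (A3) says that the wall thermalizes wherever it exerts a force.

We call $D=\{y\in\Lambda:\gamma(y)>0\}$ the *layer* and $\Lambda\setminus D$ the *bulk*. Let $T_+$ and $T_-$ be the supremum and infimum of $T$ on $D$. The phase space and the energy are

$$
\Omega=\{(q,p)\in\Lambda^N\times\mathbb R^{dN}:q_i\ne q_j\text{ for }i\ne j\},\qquad H=\tfrac12|p|^2+\mathcal V(q).
$$

The sublevel sets of $H$ are compact in $\Omega$, and we normalize $\Phi$ so that $\mathcal V\ge0$. Write

$$
\gamma_i=\gamma(q_i),\quad T_i=T(q_i),\quad \Gamma=\sum_i\gamma_i,\quad \bar q=\sum_iq_i,\quad \bar p=\sum_ip_i .
$$

The open set $\mathcal O=\{\Gamma>0\}$ consists of the states with at least one particle in the layer. The *trapped set* $\mathcal N$ consists of the states whose forward Newtonian orbit never enters $\mathcal O$. It is closed, and on it (1.1) is deterministic.

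Along a trapped orbit, $\dot{\bar q}=\bar p$ and $\dot{\bar p}=Ng$, while $\bar q$ stays bounded. Hence $\mathcal N$ is empty if $g\ne0$, and it lies in the null set $\{\bar p=0\}$ if $g=0$.

Let $\mathcal P_t$ be the transition semigroup of (1.1), and let $\|\cdot\|$ be the total variation distance.

**Theorem 1.3.**

(i) *There is exactly one invariant probability measure $\pi$ with $\pi(\mathcal N)=0$, and*
$$\lim_{t\to\infty}\|\mathcal P_t(x,\cdot)-\pi\|=0\quad\text{for every }x\notin\mathcal N.$$
*It has a density $\rho$ that is smooth on $\mathcal O$, is bounded away from zero on each set $\{H\le E\}$, and satisfies $\rho\le C_\beta e^{-\beta H}$ for every $\beta\in(0,1/T_+)$.*

(ii) *If $g\ne0$, or if $U'<0$ on $(0,\infty)$, then $\mathcal N=\emptyset$. In this case, for every $\beta>0$ there are $c,C>0$ such that*
$$\|\mathcal P_t(x,\cdot)-\pi\|\le Ce^{\beta H(x)}e^{-ct}\quad\text{for all }x\in\Omega,\ t\ge0.$$

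(iii) *Let $g=0$ and $x\in\mathcal O$. For every $s<d$,*
$$\|\mathcal P_t(x,\cdot)-\pi\|\le C_{x,s}\,t^{-s}\quad\text{for }t\ge1.$$
*Suppose also that $U(r)<0$ for large $r$ and that $U(r)\to0$ as $r\to\infty$. There is $R_*=R_*(U,N,d)$ such that, if the bulk contains a ball of radius $R_*$, then for some $c>0$*
$$\|\mathcal P_t(x,\cdot)-\pi\|\ge c\,t^{-d}\quad\text{for }t\ge1.$$

(iv) *The entropy production*
$$\Sigma=\sum_i\int\gamma_i\Big(\frac{|p_i|^2}{T_i}-d\Big)\,d\pi$$
*is nonnegative. It vanishes if and only if $T$ is constant on $D$.*

**Remark 1.4.** Nothing is assumed about the density, the width of the layer, the size of $T_+-T_-$, or the convexity of $\Lambda$. For example, $\Lambda$ may be a spherical shell with a hot inner wall and a cold outer wall. Part (iv) then says that heat flows from hot to cold.

Analyticity is used only in Lemma 3.1, but it does exclude truncated potentials. We do not treat Maxwell's reflection law or partly insulating walls, and our constants depend on $N$.

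### Overview of the Analysis

Our strategy comes from the work of Földes, Glatt-Holtz and Herzog [FGH] on the degenerately damped Lorenz system. They keep the natural Lyapunov function and locate the regions where it sees no dissipation. In each region they use scaling to isolate the dominant part of the generator and derive a lower-order corrector. The correctors are then glued together with cutoffs.

For (1.1) there are two such regions. In the first, the energy is large but is stored in the bulk or in close encounters. A virial corrector handles this region. It combines the multiplier method for locally damped waves [Zu] with a Morawetz-type pair multiplier, which Lu and Mattingly [LM] used for Coulomb forces.

The second region has bounded energy. The particles can condense into a droplet with small total momentum $\bar p$, which avoids the wall for a time of order $1/|\bar p|$. A Lyapunov function for the generator $\mathcal L$ would have to blow up like $|\bar p|^{-1}$. Since the noise diffuses $\bar p$, one would also want it to be strictly superharmonic in $\bar p$. These demands conflict in dimensions two and three.

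We therefore carry out the construction for the adjoint $\mathcal L^*$, starting from the Gibbs weight. An integrable supersolution of $\mathcal L^*$ bounds the invariant density directly, so no return time has to be estimated, and a polynomial corrector suffices near $\mathcal N$. Dual Lyapunov functions were introduced for ordinary differential equations by Rantzer [Ra]. The density bound also shows that slow droplets have probability $O(|\bar p|^d)$, which leads to the exponent in (iii).

### Organization

Section 2 gives the adjoint Lyapunov criterion and the general results that we quote. Section 3 establishes smoothing and irreducibility. Section 4 constructs the Lyapunov function and proves Theorem 1.3(i). Parts (ii) and (iii) are proved in Section 5, and part (iv) in Section 6.

## 2. Methodological Foundations: Adjoint Lyapunov Functions

Let $\nabla_i$ and $\Delta_i$ act in the variable $p_i$. The generator of the solution $X$ of (1.1) is

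$$
\mathcal L=\mathcal L_0+\sum_i\gamma_i(T_i\Delta_i-p_i\cdot\nabla_i),\qquad \mathcal L_0=p\cdot\nabla_q-\nabla\mathcal V\cdot\nabla_p .
$$

Its formal adjoint is $\mathcal L^*=\hat{\mathcal L}+d\,\Gamma$, where

$$
\hat{\mathcal L}=-\mathcal L_0+\sum_i\gamma_i(T_i\Delta_i+p_i\cdot\nabla_i).
$$

Let $Y$ be the diffusion generated by $\hat{\mathcal L}$, and let $\Theta(q,p)=(q,-p)$. Then $\Theta Y$ solves (1.1) with the sign of the friction reversed.

Both $\mathcal LH$ and $\hat{\mathcal L}H$ are at most $C(1+H)$. So $X$ and $Y$ stay in $\Omega$ for all time, and their paths depend continuously, in probability, on the initial point. Put

$$
w_t=\exp\Big(d\cdot\int_0^t\Gamma(Y_s)\,ds\Big),\qquad\text{so that}\qquad 1\le w_t\le e^{Ct}.
$$

**Lemma 2.1.** *For every nonnegative Borel functional $\Psi$ on $C([0,t];\Omega)$,*

$$
\int\mathbb E_x\Psi\big((X_{t-s})_{s\le t}\big)\,dx=\int\mathbb E_y\big[w_t\,\Psi\big((Y_s)_{s\le t}\big)\big]\,dy .
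$$

*Proof.* By monotone convergence we may assume that $\Psi$ vanishes on paths that leave $\{H<R\}$. Write (1.1) in Stratonovich form. There is no correction term, because the noise acts on $p$ with coefficients depending only on $q$. Cut off the vector fields outside $\{H\le R\}$ so that they are smooth and compactly supported.

The equation then generates a flow of diffeomorphisms. Its inverse solves the equation with all vector fields reversed, driven by the time-reversed Brownian motion [Ku, Chapter 4]. This is the equation for $Y$. Along the retained paths the noise fields are divergence free and the drift has divergence $-d\,\Gamma$. The substitution $y=X_t(x)$ therefore gives $dx=w_t\,dy$. ∎

In particular, for $f\ge0$ the measure $(f\,dx)\mathcal P_t$ has density

$$
f_t(y)=\mathbb E_y[w_tf(Y_t)]. \tag{2.1}
$$

If $f$ is bounded and continuous, then $f_t$ and $\mathcal P_tf$ are jointly continuous in time and space. By Lemma 2.1 and Itô's formula, they solve $\partial_tu=\mathcal L^*u$ and $\partial_tu=\mathcal Lu$, respectively, in the sense of distributions.

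We will use a standard consequence of the closed graph theorem. If an operator $A$ is hypoelliptic on an open set $\mathcal U$ and $K\subset\mathcal U$ is compact, then

$$
\|u\|_{C^1(K)}\le C\|u\|_{L^1(\mathcal U)}\quad\text{whenever }Au=0\text{ in }\mathcal U. \tag{2.2}
$$

**Proposition 2.2.** *Suppose that $\partial_t-\mathcal L^*$ is hypoelliptic on $\mathbb R\times\mathcal O$. Let $F\in C^2(\Omega)$ be positive and integrable, with $\mathcal L^*F\le0$ outside a compact set $K_0\subset\mathcal O$. Then for each $x\in\mathcal O$,*

$$
\mathcal P_t(x,dy)\le C_xF(y)\,dy\quad\text{for all }t\ge1, \tag{2.3}
$$

*and there is an invariant probability measure with density at most $CF$.*

*Proof.* Take a closed ball $S\subset\mathcal O$ centered at $x$. Take a compact set $K\subset\mathcal O$ that contains $K_0$ and a neighborhood of $S$. Let $f$ be a continuous probability density supported in $S$, and extend $f_t$ by zero to $t<0$.

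The extension solves $\partial_tu=\mathcal L^*u$ away from $\{0\}\times S$, and each time slice has mass at most one. By (2.2) and invariance under time translations,

$$
f_t(y)\le C_1\quad\text{on }\big([0,\infty)\times\partial K\big)\cup\big([1,\infty)\times K\big),
$$

where $C_1$ does not depend on $f$.

Now let $y\notin K$, and let $\tau$ be the first time that $Y$ hits $K$. The process $w_{t\wedge\tau}F(Y_{t\wedge\tau})$ is a nonnegative supermartingale. Since $f$ vanishes off $K$, the strong Markov property gives

$$
f_t(y)=\mathbb E_y[w_\tau f_{t-\tau}(Y_\tau);\tau\le t]\le C_1\mathbb E_y[w_\tau;\tau<\infty]\le\frac{C_1F(y)}{\min_KF}.
$$

Thus $f_t\le C_xF$ everywhere for $t\ge1$. Letting $f\,dx\to\delta_x$ proves (2.3).

The averages $n^{-1}\int_1^{n+1}\mathcal P_t(x,\cdot)\,dt$ are dominated by $C_xF$, so they are tight. By the Feller property any limit point is invariant, and it satisfies the same bound. ∎

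We also quote the following facts. Parts (a) to (c) are in [MT, Chapters 5, 6, 10, 13, 16], and part (d) is in [Pi, Li]. A kernel $P$ is *$\lambda$-irreducible* if every set of positive $\lambda$-measure is reached with positive probability from every point.

**Proposition 2.3.** *Let $P$ be an aperiodic, $\lambda$-irreducible Feller kernel on an open subset of Euclidean space, where $\lambda$ is Lebesgue measure. Suppose that $P$ has an invariant probability measure $\pi$.*

(a) *We have $\lambda\ll\pi$, and $\|P^k(x,\cdot)-\pi\|\to0$ for $\pi$-almost every $x$.*

(b) *Every compact set is small. That is, $P^k(x,\cdot)\ge\epsilon\mu$ on that set, for some $k\ge1$, some $\epsilon>0$ and some probability measure $\mu$.*

(c) *If $V\ge1$ has compact sublevel sets and $PV\le aV+b$ with $a<1$, then $\|P^k(x,\cdot)-\pi\|\le CV(x)e^{-ck}$.*

(d) *Consider two independent integer-valued renewal processes with the same aperiodic increment law. If the increments and both delays have finite moments of order $s\ge1$, then so does the first common renewal time.*

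## 3. Smoothing and Irreducibility Results

We first show that a single particle in the layer transmits noise to all the others.

**Lemma 3.1.** *Let $A_0$ be either $\mathcal L_0$ or the first-order part of $\mathcal L$. At any point with $q_1\in D$, the components of $\nabla_1$ and their iterated brackets with $A_0$ and with one another span the tangent space. Consequently $\partial_t-\mathcal L$ and $\partial_t-\mathcal L^*$ are hypoelliptic on $\mathbb R\times\mathcal O$.*

*Proof.* Work near the given point, and let $\mathfrak M$ be the module over smooth functions generated by these fields. The bracket of a component of $\nabla_j$ with $A_0$ is the corresponding component of $\nabla_{q_j}$, modulo $\nabla_j$. So if $\mathfrak M$ contains the components of $\nabla_j$, it contains those of $\nabla_{q_j}$. This applies to $j=1$.

Put $W(z)=U(|z|)$. Taking repeated brackets of $A_0$ with the components of $\nabla_{q_1}$ shows that $\mathfrak M$ contains

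$$
\sum_{j\ne1}\partial_{q_1}^k\big[\nabla W(q_j-q_1)\big]\cdot\nabla_j\qquad\text{for every multi-index }k\ne0 .
$$

It suffices to show that these fields span the $(p_2,\dots,p_N)$ directions.

If they do not, there is $(\xi_j)_{j\ne1}\ne0$ such that all derivatives of positive order of

$$
h(y)=\sum_{j\ne1}\xi_j\cdot\nabla W(q_j-y)
$$

vanish at $y=q_1$. The function $h$ is analytic on the connected set $\mathbb R^d\setminus\{q_2,\dots,q_N\}$, so it is constant. But if $\xi_j\ne0$, then as $r\downarrow0$,

$$
h(q_j-r\xi_j/|\xi_j|)=|\xi_j|U'(r)+O(1)\to-\infty,
$$

a contradiction.

Since $\gamma_1T_1>0$ near the point and the particles can be relabeled, the last assertion follows from Hörmander's theorem [Hö]. ∎

For $x\notin\mathcal N$, let $t_*(x)$ be the first entrance time of the Newtonian orbit of $x$ into $\mathcal O$.

**Lemma 3.2.**

(a) *For bounded Borel $f$, the function $(t,x)\mapsto\mathcal P_tf(x)$ is continuous on $(0,\infty)\times\mathcal O$.*

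(b) *If $\mathcal P_t(x,A)=0$ for all $t>0$ and $x\in\mathcal O$, then the same holds for all $x\notin\mathcal N$ and $t>t_*(x)$.*

(c) *For $x\notin\mathcal N$ and $t>t_*(x)$, the measure $\mathcal P_t(x,\cdot)$ is absolutely continuous. Started from such an $x$, the process never enters $\mathcal N$.*

*Proof.* For continuous $f$, estimate (2.2) bounds the local Lipschitz constant of $\mathcal P_tf(x)$ by $C\|f\|_\infty$. So the transition probabilities are locally Lipschitz in total variation, which gives (a).

A path that avoids $\mathcal O$ on $[0,t]$ solves Newton's equations there. Hence for $t>t_*(x)$, almost surely $X_s\in\mathcal O$ for some rational $s\in(0,t)$. The Markov property at these times gives (b).

If $A$ is a null set, then $\mathcal P_t\mathbf 1_A=0$ almost everywhere by (2.1). By (a) it vanishes on $\mathcal O$, and (b) gives absolute continuity. The last claim follows because $\mathcal N$ is null and absorbing. ∎

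The next proof adapts an argument of Hairer [Ha].

**Proposition 3.3.** *Let $h>0$, let $x\notin\mathcal N$, and let $A$ have positive Lebesgue measure. Then $\mathcal P_{kh}(x,A)>0$ for some $k\ge1$. The same holds for the process $\Theta Y$.*

*Proof.* Replace $(\gamma,T)$ by $(\gamma T,1)$. The new system satisfies Assumption 1.2 and has the same noise and the same sets $\mathcal O$ and $\mathcal N$. Its drift differs from the drifts of $X$ and $\Theta Y$ by the noise matrix applied to a continuous function. None of the three processes explodes, so by Girsanov's theorem their laws on finite time intervals are equivalent.

We may therefore assume that $T\equiv1$. Then $\mathcal L^*e^{-H}=0$. By (2.1) the Gibbs probability measure $\pi^0\propto e^{-H}dx$ is subinvariant, and hence invariant.

Put

$$
Z=\{x:\mathcal P_{kh}(x,A)=0\text{ for all }k\ge1\},\qquad u_t=\mathcal P_t\mathbf 1_Z .
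$$

Then $u_{kh}\ge\mathbf 1_Z$, and invariance of $\pi^0$ forces equality almost everywhere. The $L^2(\pi^0)$ norm of $u_t$ is nonincreasing and returns to its initial value at the times $kh$. So

$$
\int u_t^2\,d\pi^0=\pi^0(Z)=\int u_t\,d\pi^0\quad\text{for all }t.
$$

Thus $u_t\in\{0,1\}$ almost everywhere.

The set $\mathcal O$ is connected. Indeed, for each component $D'$ of $D$ the set $\{q_i\in D'\}\subset\Omega$ is connected, because the collision set has codimension $d\ge2$. Any two such sets with different indices $i$ intersect, and $N\ge2$.

By Lemma 3.2(a), $u$ equals a constant $c\in\{0,1\}$ on $(0,\infty)\times\mathcal O$. By Lemma 3.2(b), applied to $Z$ or its complement, $u_t(x)=c$ whenever $x\notin\mathcal N$ and $t>t_*(x)$.

If $c=1$, then $Z$ has full measure, which contradicts $\pi^0\mathcal P_h(A)=\pi^0(A)>0$. So $c=0$. Since $u_{kh}=1$ on $Z$, we conclude that $Z\subset\mathcal N$. ∎

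## 4. Existence in the Absence of Bulk Damping

The main result of this section supplies the function required by Proposition 2.2.

**Proposition 4.1.** *For each $\beta\in(0,1/T_+)$ there is $\psi\in C^\infty(\Omega)$, with $|\psi|\le C(1+|p|)$, such that $F=e^{-\beta H+\psi}$ satisfies $\mathcal L^*F\le0$ outside a compact subset of $\mathcal O$.*

### 4.1. Derivation of the Lyapunov Function

For $F=e^{-\beta H+\psi}$, a direct computation gives $\mathcal L^*F=\mathcal A[\psi]\,F$, where

$$
\mathcal A[\psi]=-\mathcal L_0\psi+\sum_i\gamma_i\Big[(1-\beta T_i)(d-\beta|p_i|^2)+(1-2\beta T_i)\,p_i\cdot\nabla_i\psi+T_i\Delta_i\psi+T_i|\nabla_i\psi|^2\Big]. \tag{4.1}
$$

With $\psi=0$, this is negative when the particles in the layer are fast, but it can be positive when they are slow.

We are free to discard a set of the form $\{H\le E,\ \Gamma\ge\eta\}$, since it is a compact subset of $\mathcal O$. Two regions remain: large $H$, and bounded $H$ with small $\Gamma$.

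### 4.2. Scaling Arguments and the Two Correctors

**Large energy.** Under $p\mapsto\lambda p$, the free transport in $\mathcal L_0$ has order $\lambda$, while the bracket in (4.1) has order $\lambda^2$. A corrector linear in $p$ can therefore carry the negative term from the layer into the bulk, and it changes the bracket only at lower order. This corrector must also detect potential energy.

Write

$$
r_{ij}=|q_i-q_j|,\qquad e_{ij}=\frac{q_i-q_j}{r_{ij}},\qquad \phi_{ij}=-U'(r_{ij}),
$$

and set

$$
\mathcal E=|p|^2+\frac12\sum_i|\nabla\Phi(q_i)|+\frac1{2N}\sum_{i<j}|\phi_{ij}| .
$$

By (A1) and (A2), $\mathcal E\to\infty$ as $H\to\infty$.

**Lemma 4.2.** *There is a smooth function $G$ on $\Omega$, linear in $p$ with bounded coefficients, such that*

$$
\mathcal L_0G\ge\mathcal E-C_0\sum_i\gamma_i|p_i|^2-C_0 . \tag{4.2}
$$

*In particular, $H$ is bounded on $\mathcal N$.*

*Proof.* The set $\{\gamma\le\gamma_0/2\}$ is compact in $\Lambda$. Choose $m\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ with $m(y)=y$ near this set and with $m=\nabla\operatorname{dist}(\cdot,\partial\Lambda)$ in $\Lambda$ near $\partial\Lambda$. Then

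$$
p_i\cdot Dm(q_i)p_i\ge(1-C\gamma_i)|p_i|^2,\qquad -m\cdot\nabla\Phi\ge|\nabla\Phi|-C .
$$

For $G_1=\sum_im(q_i)\cdot p_i$, the pair forces contribute $\sum_{i<j}\phi_{ij}(m(q_i)-m(q_j))\cdot e_{ij}$ to $\mathcal L_0G_1$. Each term is at least $-Cr_{ij}|\phi_{ij}|$. Treating small and large $r_{ij}$ separately, this is at least $-\frac1{2N}|\phi_{ij}|-C$. Hence

$$
\mathcal L_0G_1\ge|p|^2+\sum_i|\nabla\Phi(q_i)|-\frac1{2N}\sum_{i<j}|\phi_{ij}|-C\sum_i\gamma_i|p_i|^2-C .
$$

Next, let $n_i=\sum_{j\ne i}e_{ij}$ and

$$
G_2=\sum_in_i\cdot p_i=\mathcal L_0\sum_{i<j}r_{ij}.
$$

Since $\sum r_{ij}$ is convex, $\mathcal L_0G_2\ge\sum_in_i\cdot\mathcal L_0p_i$. The pair forces contribute $\sum_{i<k}\phi_{ik}(n_i-n_k)\cdot e_{ik}$ to the right side. The map $z\mapsto z/|z|$ is monotone, so

$$
(n_i-n_k)\cdot e_{ik}=2+\sum_{j\ne i,k}(e_{ij}-e_{kj})\cdot e_{ik}\in[2,2N].
$$

As $\phi_{ik}$ is bounded below, we obtain

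$$
\mathcal L_0G_2\ge2\sum_{i<k}|\phi_{ik}|-N\sum_i|\nabla\Phi(q_i)|-C .
$$

The function $G=G_1+G_2/(2N)$ therefore satisfies (4.2).

On a trapped orbit of large energy, (4.2) would give $\dot G\ge1$ for all time. This is impossible because $G$ is bounded on each energy surface. ∎

Fix $a=\beta(1-\beta T_+)/(2C_0)$. Since $\nabla_iG$ is bounded and $\Delta_iG=0$, (4.1) and (4.2) give

$$
\mathcal A[aG]\le-a\mathcal E+aC_0+\sum_i\gamma_i\big[-aC_0|p_i|^2+C|p_i|+C\big]\le-a\mathcal E+C .
$$

We can thus choose $E_1$ so that

$$
\mathcal A[aG]\le-1\quad\text{and}\quad a(\mathcal E-C_0)\ge1\qquad\text{on }\{H\ge E_1\}. \tag{4.3}
$$

**Bounded energy and small $\Gamma$.** The positive terms in (4.1) are now of size $\Gamma$. If $\Gamma<\gamma_0$, no particle feels the wall force, so $\mathcal L_0\bar p=Ng$.

Suppose that $g=0$. Under $\bar p\mapsto\lambda^{-1}\bar p$, the dominant part of $\hat{\mathcal L}$ on functions of $(\bar q,\bar p)$ is

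$$
-\bar p\cdot\nabla_{\bar q}+\Big(\sum_i\gamma_iT_i\Big)\Delta_{\bar p}.
$$

Its two terms have orders $\lambda^{-1}$ and $\lambda^2\Gamma$, and either may prevail. We use one summand for each. When $g\ne0$, the field alone suffices. Accordingly, define

$$
\psi_0=\begin{cases}\bar q\cdot\bar p-\kappa|\bar p|^2&\text{if }g=0,\\ g\cdot\bar p&\text{if }g\ne0,\end{cases}
$$

where $\kappa\ge1$ is chosen below. On $\{\Gamma<\gamma_0\}$, the function $\mathcal L_0\psi_0$ equals $|\bar p|^2$ in the first case and $N|g|^2$ in the second.

### 4.3. Gluing

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set

$$
\psi=\chi(H-E_1)\,aG+\big(1-\chi(H-E_1-1)\big)\psi_0 .
$$

The cutoffs depend only on $H$, so $\mathcal L_0$ does not act on them, and every error they create in (4.1) carries a factor $\gamma_i$. They are also staggered, so each corrector is fully present wherever the other is being cut off. Clearly $|\psi|\le C(1+|p|)$.

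### 4.4. Rigorous Bounds on $F$

*Proof of Proposition 4.1.* We choose $\kappa$ first and then $\eta\in(0,\gamma_0)$. The following three regions cover the complement of $K_0=\{H\le E_1+2,\ \Gamma\ge\eta\}$.

*Region 1: $H\le E_1+1$ and $\Gamma\le\eta$.* Here $\psi=\chi(H-E_1)aG+\psi_0$. By (4.2) and (4.3),

$$
-\mathcal L_0\big(\chi(H-E_1)aG\big)\le C\Gamma.
$$

If $g\ne0$, then $\mathcal A[\psi]\le-N|g|^2+C\Gamma$, which is negative for small $\eta$.

If $g=0$, then

$$
\nabla_i\psi=-2\kappa\bar p+O(1),\qquad \Delta_i\psi=-2d\kappa+O(1),
$$

with error terms independent of $\kappa$. Using $\kappa|\bar p|\le1+\kappa^2|\bar p|^2$, we find a constant $C_1$, independent of $\kappa$ and $\eta$, such that

$$
\mathcal A[\psi]\le-|\bar p|^2+\Gamma\big(C_1-2d\kappa T_-+C_1\kappa^2|\bar p|^2\big).
$$

Choose $\kappa$ with $2d\kappa T_-\ge C_1$, and then require $\eta\le1/(C_1\kappa^2)$. This gives $\mathcal A[\psi]\le0$.

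*Region 2: $E_1+1\le H\le E_1+2$ and $\Gamma\le\eta$.* Here $\psi=aG+(1-\chi(H-E_1-1))\psi_0$. We have $\mathcal L_0\psi_0\ge0$, and (4.2) and (4.3) give $-a\mathcal L_0G\le-1+C\Gamma$. The sum in (4.1) is at most $C_\kappa\Gamma$. So $\mathcal A[\psi]\le0$ after a further decrease of $\eta$.

*Region 3: $H\ge E_1+2$.* Here $\psi=aG$, and (4.3) applies. ∎

*Proof of Theorem 1.3(i).*

**Step 1: existence.** Lemma 3.1 and Propositions 2.2 and 4.1 give an invariant probability measure $\pi=\rho\,dx$. Given $\beta<1/T_+$, we may apply Proposition 4.1 with a slightly larger exponent to absorb $\psi$. Thus

$$
\mathcal P_t(x,dy)\le C_{x,\beta}\,e^{-\beta H(y)}\,dy\qquad\text{for }x\in\mathcal O,\ t\ge1. \tag{4.4}
$$

**Step 2: convergence and uniqueness.** By Lemma 3.2(c), $\mathcal P_1$ restricts to a Feller kernel on $\Omega\setminus\mathcal N$. By Proposition 3.3, all its powers are irreducible with respect to Lebesgue measure, so it is aperiodic.

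Proposition 2.3(a) shows that $\pi$ is equivalent to Lebesgue measure and that $\mathcal P_k(x,\cdot)\to\pi$ in total variation for almost every $x$. Lemma 3.2(c) extends this to every $x\notin\mathcal N$. The distance to $\pi$ is nonincreasing in time, so convergence holds along real times too.

Uniqueness follows, and (4.4) gives $\rho\le C_\beta e^{-\beta H}$. Since $\mathcal L^*\rho=0$, Lemma 3.1 shows that $\rho$ is smooth on $\mathcal O$.

We also record that

$$
\text{from any }x\notin\mathcal N,\text{ the process visits each nonempty open set almost surely.} \tag{4.5}
$$

Indeed, if $v(x)$ is the probability of avoiding such a set forever, then $v(x)\le\mathcal P_tv(x)\to\int v\,d\pi$. The limit is zero because $\pi$ is ergodic and has full support.

**Step 3: the lower bound.** Choose an open ball $B$, with $\bar B\subset\mathcal O$, on which $\rho\ge c>0$. Put

$$
\hat v(y)=\mathbb P_y(Y\text{ ever visits }B).
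$$

By (2.1), $\rho(y)\ge\mathbb E_y\rho(Y_t)$ for almost every $y$. By Lemma 2.1, for almost every $y$ the variable $Y_t$ almost surely avoids any given null set. So for almost every $y$, the process $\rho(Y_t)$ is a supermartingale along the dyadic times. It follows that $\rho\ge c\,\hat v$ almost everywhere.

The function $\hat v$ is lower semicontinuous, and it is positive off $\Theta\mathcal N$ by Proposition 3.3. For large $E$, the compact set $K'=\bar B\cup\{H=E\}$ is disjoint from $\Theta\mathcal N$ by Lemma 4.2. Hence $\hat v\ge c_E>0$ on $K'$.

By Lemma 2.1 and $w_t\ge1$,

$$
\int_{H<E}\mathbb P_y(Y\text{ avoids }K'\text{ on }[0,t])\,dy\le\int_{H<E}\mathbb P_x(X\text{ avoids }K'\text{ on }[0,t])\,dx .
$$

The right side tends to zero by (4.5). So $Y$ hits $K'$ almost surely from almost every point of $\{H<E\}$. By the strong Markov property, $\hat v\ge c_E$ at those points. ∎

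## 5. Sensitivity of the Relaxation Rate

The high-energy corrector also works for the generator itself. Let $\beta\in(0,1/T_+)$, keep $a$ as in Section 4.2, and put $V=e^{\beta H-aG}$. Then (4.2) gives

$$
\frac{\mathcal LV}{V}\le-a\mathcal L_0G+\sum_i\gamma_i\big[-\beta(1-\beta T_i)|p_i|^2+C|p_i|+C\big]\le-a\mathcal E+C . \tag{5.1}
$$

### 5.1. Exponential relaxation in the absence of trapping

*Proof of Theorem 1.3(ii).* We already know that $\mathcal N=\emptyset$ if $g\ne0$. Suppose that $g=0$ and $U'<0$. Along a trapped orbit,

$$
\frac{d}{dt}(q\cdot p)=|p|^2+\sum_{i<j}r_{ij}\phi_{ij}.
$$

The right side has a positive lower bound on the energy surface, while $q\cdot p$ is bounded there. So again $\mathcal N=\emptyset$.

By (5.1), $\mathcal LV\le-V+C$, and hence $\mathcal P_1V\le e^{-1}V+C$. Apply Proposition 2.3(c) to a multiple of $V$. The stated bound follows because $V\le Ce^{2\beta H}$ and $\beta$ may be taken arbitrarily small. ∎

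### 5.2. The polynomial upper bound

Assume for the rest of this section that $g=0$. For $\delta>0$ let

$$
\mathcal G_\delta=\{|\bar p|\ge\delta,\ H\le1/\delta\}.
$$

Write $\tau_K$ for the first time that $X$ hits a set $K$. The density bound controls the time spent outside $\mathcal G_\delta$. The next lemma controls the time spent inside it.

**Lemma 5.1.** *For each $\varepsilon\in(0,1)$ there is a compact set $K\subset\Omega\setminus\mathcal N$, with nonempty interior, such that for all small $\delta$,*

$$
\sup_x\mathbb E_x\int_0^{\tau_K}\mathbf 1_{\mathcal G_\delta}(X_t)\,dt\le C\delta^{-1-\varepsilon}.
$$

*Proof.* By Lemma 4.2 and (5.1), we may fix a large $E$ such that $\mathcal N\subset\{H<E\}$ and

$$
\mathcal L\log V\le\mathcal LV/V\le-1\quad\text{on }\{H\ge E\}.
$$

Set

$$
K=\{H=E\}\cup\{H\le E,\ |\bar p|\ge r\},
$$

where $r\le1/2$ is chosen below, and let $\delta\le r$. By the strong Markov property it suffices to consider $x\in\mathcal G_\delta\setminus K$.

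If $H(x)>E$, Dynkin's formula for $\log V$ gives $\mathbb E_x\tau_K\le C(1+H(x))\le C/\delta$.

Otherwise the process stays in $\{H\le E,\ |\bar p|\le r\}$ until $\tau_K$. On this set define

$$
R=(\delta^2+|\bar p|^2)^{1/2},\qquad W=-\frac{2\,\bar q\cdot\bar p}{R^2}-A\delta^{-1-\varepsilon}R^\varepsilon .
$$

Since $W$ depends only on $(\bar q,\bar p)$,

$$
\mathcal LW=\bar p\cdot\nabla_{\bar q}W+b\cdot\nabla_{\bar p}W+\Big(\sum_i\gamma_iT_i\Big)\Delta_{\bar p}W .
$$

Here $b=-\sum_i(\nabla\Phi(q_i)+\gamma_ip_i)$, and $|b|\le C\Gamma$ by (A3).

The first term equals $-2|\bar p|^2/R^2$, which is at most $-\mathbf 1_{\{|\bar p|\ge\delta\}}$. Moreover,

$$
|\nabla_{\bar p}R^\varepsilon|\le R^{\varepsilon-1},\qquad \Delta_{\bar p}R^\varepsilon\ge\varepsilon(d-2+\varepsilon)R^{\varepsilon-2}\ge\varepsilon^2R^{\varepsilon-2}.
$$

Since $R\le2r\le1$, there is $C_2$, independent of $A$, $r$ and $\delta$, such that

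$$
\mathcal LW\le-\mathbf 1_{\{|\bar p|\ge\delta\}}+\Gamma\Big[C_2R^{-3}+A\delta^{-1-\varepsilon}R^{\varepsilon-2}\big(2C_2r-\varepsilon^2T_-\big)\Big].
$$

Choose $r$ with $4C_2r\le\varepsilon^2T_-$, and take $A=2C_2/(\varepsilon^2T_-)$. The bracket is then nonpositive, because $R\ge\delta$ implies $\delta^{-1-\varepsilon}R^{\varepsilon-2}\ge R^{-3}$. Since $|W|\le C\delta^{-1-\varepsilon}$, Dynkin's formula completes the proof. ∎

*Proof of the upper bound in Theorem 1.3(iii).* We may assume $1\le s<d$. Choose $\varepsilon\in(0,1)$ with $s<d/(1+2\varepsilon)$, and let $K$ be given by Lemma 5.1.

**Step 1: regeneration.** The measures $\mathcal P_u(z,\cdot)$, for $z\in K$ and $u\in[0,2]$, form a weakly compact family on $\Omega\setminus\mathcal N$. So some compact subset of $\Omega\setminus\mathcal N$ has mass at least $1/2$ under all of them. That subset is small by Proposition 2.3(b). Hence there are $n_0\ge1$, $\epsilon_0\in(0,1)$ and a probability measure $\mu$ such that

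$$
\mathcal P_t(z,\cdot)\ge\epsilon_0\mu\qquad\text{for }z\in K,\ t\in[n_0,n_0+2].
$$

Let $\sigma_0=0$, and let $\tau_k$ be the first visit to $K$ at or after $\sigma_{k-1}$. It is finite by (4.5). Put

$$
\sigma_k=\lceil\tau_k\rceil+n_0+\xi_k,
$$

where the $\xi_k\in\{0,1\}$ are independent fair coins.

We use the splitting construction of [MT, Chapter 5]. Conditionally on the path and the coins, declare the $k$-th attempt successful with probability

$$
\epsilon_0\,\frac{d\mu}{d\mathcal P_{\sigma_k-\tau_k}(X_{\tau_k},\cdot)}(X_{\sigma_k}).
$$

Given the history up to $\tau_k$ and the coin $\xi_k$, success has probability $\epsilon_0$, and upon success $X_{\sigma_k}$ has law $\mu$. The successful times $\sigma_k$ therefore form an integer-valued renewal process. The coins make its increments aperiodic. Let $\mathsf T$ be the first successful time.

**Step 2: the tail of $\mathsf T$.** Suppose that the initial law $\nu$ satisfies

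$$
\nu\mathcal P_t\le Ce^{-\beta H}dx\quad\text{for all }t\ge0. \tag{5.2}
$$

This holds for $\pi$, and for $\mathcal P_1(x,\cdot)$ by (4.4). It also holds for $\mu$, since $\pi\ge\epsilon_0\pi(K)\mu$. Integrating the Gaussian bound in $p$ gives

$$
\mathbb P_\nu(X_t\notin\mathcal G_\delta)\le C\delta^d\quad\text{for all }t\ge0. \tag{5.3}
$$

For large $n$, take $\delta=n^{-1/(1+2\varepsilon)}$ and $j=\lceil\log^2n\rceil$. Let $M=C\delta^{-1-\varepsilon}$ be the bound in Lemma 5.1. By Markov's inequality and the strong Markov property, the time spent in $\mathcal G_\delta$ during any one interval $[\sigma_{k-1},\tau_k]$ exceeds $2Mj$ with probability at most $2^{-j}$.

Outside an event of probability $(1-\epsilon_0)^j+j2^{-j}$, one of the first $j$ attempts succeeds, and the time spent in $\mathcal G_\delta$ before $\mathsf T$ is at most

$$
j(2Mj+n_0+2)\le n/2 .
$$

If also $\mathsf T>n$, then $X$ spends at least half of $[0,n]$ outside $\mathcal G_\delta$. By (5.3) and Markov's inequality, this has probability at most $C\delta^d$. Consequently

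$$
\mathbb P_\nu(\mathsf T>n)\le Cn^{-d/(1+2\varepsilon)},\qquad\text{and so}\qquad\mathbb E_\nu\mathsf T^s<\infty .
$$

**Step 3: coupling.** Run two independent copies, started from $\mathcal P_1(x,\cdot)$ and from $\pi$. By Step 2 and Proposition 2.3(d), their first common renewal time $\mathsf T'$ has a finite moment of order $s$. Given $\mathsf T'$, each copy has law $\mu$ at that time. Therefore

$$
\|\mathcal P_{n+1}(x,\cdot)-\pi\|\le\mathbb P(\mathsf T'>n)\le Cn^{-s}.
$$

Monotonicity in time finishes the proof. ∎

### 5.3. Slow relaxation in the presence of droplets

*Proof of the lower bound in Theorem 1.3(iii).* Let $\mathcal W=\sum_{i<j}U(r_{ij})$, and let $e_k$ be its infimum over configurations of $k$ particles in $\mathbb R^d$.

We first recall why low-energy configurations are bound. Suppose inductively that $e_k$ is attained for every $k<N$, starting from $e_1=0$. Placing two minimizers far apart and using $U<0$ at large distances gives

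$$
e_N<e_*:=\min_{0<k<N}(e_k+e_{N-k}).
$$

A configuration of large diameter splits into two groups that are far from each other, so its energy is at least $e_*-o(1)$. Fix $e\in(e_N,e_*)$. Then there is $R_*$ such that $\mathcal W<e$ forces the diameter to be at most $R_*-2$. In particular $e_N$ is attained, which closes the induction.

Suppose that the bulk contains the ball $B(y_0,R_*)$. For $t\ge1$ let

$$
A_t=\Big\{\tfrac12\sum_i|p_i-\bar p/N|^2+\mathcal W(q)<e,\quad|\bar q/N-y_0|<1,\quad|\bar p|<1/t\Big\}.
$$

These sets have volume $ct^{-d}$ and uniformly bounded energy. By part (i), $\pi(A_t)\ge c't^{-d}$.

While all particles are in $B(y_0,R_*)$, the first quantity in the definition of $A_t$ is conserved, and the center of mass moves with velocity $\bar p/N$. So the backward Newtonian orbit of any point of $A_t$ keeps all particles in this ball for a time $t$.

A path of (1.1) that ends in $A_t$ at time $t$ must coincide with such an orbit, by backward uniqueness for Newton's equations. It therefore cannot start in $\mathcal O$. Hence $\mathcal P_t(x,A_t)=0$ for $x\in\mathcal O$, and the bound follows. ∎

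## 6. Heat Flow in the Presence of a Temperature Gradient

We use the time-reversal argument familiar from oscillator networks [EPR2, MNV]. The bounds on $\rho$ justify it in the present setting.

*Proof of Theorem 1.3(iv).* Start $X$ from $\pi$, put $h_i=\sqrt{2\gamma_i/T_i}\,p_i$, and define

$$
\Xi_t=\frac{\rho(X_t)}{\rho(X_0)}\exp\Big(\sum_i\int_0^th_i\cdot dB_i-\frac12\sum_i\int_0^t|h_i|^2\,ds+d\cdot\int_0^t\Gamma\,ds\Big).
$$

The first two terms in the exponent give the Girsanov density of $\Theta Y$ with respect to $X$. Hence, by Lemma 2.1,

$$
\mathbb E\,\Xi_t=\int\mathbb E_y[w_t\,\rho(\Theta Y_t)]\,dy=1 .
$$

The upper bound on $\rho$ shows that $\log\rho$ and $|p|^2$ are $\pi$-integrable. Stationarity then gives $\mathbb E\log\Xi_t=-t\Sigma$, and Jensen's inequality yields $\Sigma\ge0$.

If $T$ is constant on $D$, then $\Sigma=-T^{-1}\int\mathcal LH\,d\pi=0$.

Conversely, suppose that $\Sigma=0$. Then $\Xi_t=1$ almost surely for every $t$. On $\mathcal O$ the density $\rho$ is smooth and positive. Apply Itô's formula to $\log\rho(X_t)$ up to the exit time from a small ball in $\mathcal O$. Comparing martingale parts gives

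$$
\nabla_i\log\rho=-p_i/T_i\qquad\text{wherever }q_i\in D. \tag{6.1}
$$

The equation $\mathcal L^*\rho=0$ now reduces to $\mathcal L_0\log\rho=0$ on $\mathcal O$.

On $\{q_1\in D\}$, (6.1) shows that $\mathcal L_0\log\rho$ is a polynomial in $p_1$ with cubic part

$$
\frac{|p_1|^2\,p_1\cdot\nabla T(q_1)}{2T_1^2}.
$$

So $T$ is locally constant on $D$.

Let $T=T'$ on a component $D'$ of $D$. On the connected set $\{q_1\in D'\}$, the function $\log\rho+H/T'$ is annihilated by $\nabla_1$ and by $\mathcal L_0$, and hence by all their brackets. By Lemma 3.1 it is constant. Thus $\nabla_2\log\rho=-p_2/T'$ on this set. Placing $q_2$ anywhere in $D$ and comparing with (6.1) shows that $T\equiv T'$ on $D$. ∎
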